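# The Picard Group of Unitary Modular Varieties

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the rational Picard group of the quotient of the complex $m$-ball, $m\ge 4$, by a congruence subgroup of a unitary group over an imaginary quadratic field. For lattices that split a hyperbolic plane, we prove that it is generated by Heegner divisors. This is the unitary analogue of the Noether–Lefschetz conjecture. For an arbitrary congruence subgroup, the Néron–Severi group is a direct sum indexed by indefinite quaternion algebras, and the Heegner divisors span exactly the summand of the matrix algebra. All the other summands occur. We realize them by fibres of maps to a CM elliptic curve. The proofs use the congruence relation in place of the endoscopic classification.

*2020 Mathematics Subject Classification:* 11F27, 11F55, 11G18, 14C22, 14G35.

*Key words and phrases:* Heegner divisor, Picard group, unitary modular variety, theta correspondence.

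## 1 Introduction and statement of results

The Borcherds products on $\mathrm U(1,m)$ constructed by Hofmann [Hof] provide enough relations among Heegner divisors to make their generating series modular. For lattices that split a hyperbolic plane, Yao [Ya] recently computed the dimension of the span of the coefficients of this series. These results describe a subgroup of the Picard group. They leave open whether the Picard group contains anything besides Heegner divisors, cf. [Ya, §1.3]. We answer this question for $m\ge4$.

Let $\mathbb F=\mathbb Q(\delta)$ be an imaginary quadratic field of discriminant $D_{\mathbb F}=\delta^2$, with ring of integers $\mathcal O$. Let $V$ be a hermitian space over $\mathbb F$ of signature $(1,m)$. **Throughout, $m\ge4$.** Denote by $\mathbb B$ the ball of positive lines in $V(\mathbb C)$. For a congruence subgroup $\Gamma\subset \mathrm U(V)$, put $X_\Gamma=\Gamma\backslash\mathbb B$. If $\lambda\in V$ has negative norm, the image of $\lambda^\perp\subset\mathbb B$ in $X_\Gamma$ is called a *prime Heegner divisor*.

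As in [Hof], a lattice is even if its norms are integers, and duals are taken with respect to the trace form. A hyperbolic plane is a lattice $\mathcal Oe\oplus\mathcal Oe'$ with $e,e'$ isotropic and $\langle e,e'\rangle=\delta^{-1}$.

**Theorem 1.1.** *Let $L\subset V$ be an even lattice having a hyperbolic plane as an orthogonal summand. Let $\Gamma\subset\mathrm U(L)$ contain the discriminant kernel. Then $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}$ is finite-dimensional and is spanned by prime Heegner divisors.*

For unimodular $L$ and $n<0$, let $\mathbf H(n)$ be the sum of the $\lambda^\perp$ over all $\lambda\in L$ of norm $n$.

**Corollary 1.2.** *Let $L$ be even and unimodular, let $\Gamma=\mathrm U(L)$, and let $h$ be the class number of $\mathbb F$. Then*
$$\dim\operatorname{Pic}(X_\Gamma)_{\mathbb Q}\le 1+h\cdot\dim S_{m+1}(\mathrm{SL}_2(\mathbb Z)).$$
*If $h=1$, equality holds and the divisors $\mathbf H(n)$ span $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}$.*

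For example, if $m=5$, $9$ or $13$, every divisor has a multiple which is the divisor of an automorphic form.

Theorem 1.1 fails for general $\Gamma$. To describe how, let $\mathcal Q=\mathbb Q_{>0}/N(\mathbb F^\times)$. Through $d\mapsto(D_{\mathbb F},d)$, this is the set of indefinite quaternion algebras over $\mathbb Q$ split by $\mathbb F$, and $d=1$ is the matrix algebra. Write $\operatorname{NS}(X_\Gamma)_{\mathbb Q}$ for the image of $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}$ in $H^2(X_\Gamma,\mathbb Q)$.

**Theorem 1.3.** *For every congruence subgroup $\Gamma$, the space $H^{1,1}(X_\Gamma)$ is spanned by divisor classes. There is an orthogonal decomposition*
$$\operatorname{NS}(X_\Gamma)_{\mathbb Q}=\bigoplus_{d\in\mathcal Q}\operatorname{NS}_d(X_\Gamma),$$
*compatible with change of level and Hecke operators, with the following properties.*

1. *The prime Heegner divisors span exactly $\operatorname{NS}_1(X_\Gamma)$.*
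2. *For each $d$, we have $\operatorname{NS}_d(X_\Gamma)\ne0$ for all sufficiently small $\Gamma$.*

The missing divisors can be written down. Put $E=\mathbb C/\mathcal O$.

**Theorem 1.4.** *For every congruence subgroup $\Gamma$, there is a congruence subgroup $\Gamma'\subset\Gamma$ such that $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}$ is spanned by the push-forwards of fibres of non-constant morphisms $X_{\Gamma'}\to E$. These morphisms are integrals of theta series.*

For orthogonal groups, generation by special divisors is a theorem of Bergeron, Li, Millson and Moeglin [BLMM]. The closest earlier work for unitary groups is that of Bergeron, Millson and Moeglin [BMM] on *compact* ball quotients; see also [BR] for surfaces. They prove that low-degree cohomology consists of theta lifts, and they factor the Kudla–Millson cocycle into a holomorphic and an antiholomorphic one. We use this factorization. They also point out that special divisors do not span in general, and that they have no explicit construction of the remaining divisors.

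Both [BMM] and [BLMM] obtain a pole of the standard $L$-function from the endoscopic classification. We obtain it from the congruence relation at split primes and a bound on matrix coefficients at inert primes. The holomorphic theta forms we use go back to Kazhdan [Ka] and Shimura [Sh]. Complex multiplication on the Albanese variety is known from [MR] and [Li]; we derive the form of it that we need. Our method does not cover $m\le3$.

Sections 2 and 3 contain the preliminaries on harmonic forms and on the Weil representation. The pole is found in section 4. In section 5 we show that theta forms account for all of $H^{1,0}$ and $H^{1,1}$. Sections 6 and 7 prove Theorems 1.4 and 1.3. Section 8 contains a more general version of Theorem 1.1 and the proof of the corollary.

## 2 Modular varieties and harmonic forms

**Groups.** Put $G=\mathrm U(V)$ and $G'=\mathrm{SU}(V)$, and write $[G]=G(\mathbb Q)\backslash G(\mathbb A)$. Let $K\simeq\mathrm U(m)$ be the stabilizer in $G'(\mathbb R)$ of a base point of $\mathbb B$. It acts on the holomorphic tangent space by $\tau_1=\mathfrak p^+=\mathrm{st}\otimes\det$. Let $\tau_2$ be the trace zero part of $\mathfrak p^+\otimes\mathfrak p^-$. From now on, $k\in\{1,2\}$.

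**Divisor classes.** If $\Gamma'$ is normal in $\Gamma$, the rational Picard and cohomology groups of $X_\Gamma$ are the $\Gamma/\Gamma'$-invariants in those of $X_{\Gamma'}$.

If $\Gamma$ is neat, then $\Gamma\subset G'(\mathbb Q)$, and $X_\Gamma$ has a smooth projective compactification $\overline X_\Gamma$. Its boundary is a disjoint union of abelian varieties with negative normal bundles. By the Gysin sequence and hard Lefschetz on the boundary, the map $H^k(\overline X_\Gamma)\to H^k(X_\Gamma)$ is bijective for $k=1$. For $k=2$ it is surjective, and the boundary components form a basis of its kernel. Hence $H^k(X_\Gamma)$ is pure, and there is an exact sequence
$$0\to\operatorname{Pic}^0(\overline X_\Gamma)_{\mathbb Q}\to\operatorname{Pic}(X_\Gamma)_{\mathbb Q}\to\operatorname{NS}(X_\Gamma)_{\mathbb Q}\to0.\tag{1}$$

**The tower.** Let $H^k=\varinjlim_\Gamma H^k(X_\Gamma,\mathbb C)$. By strong approximation, this is an admissible representation of $G'(\mathbb A_f)$. Since $k<m$, every class has a unique square-integrable harmonic representative [Zu]. Thus $H^k$ is unitary, and so semisimple. The identification respects Hodge types, because smooth $k$-forms on $\overline X_\Gamma$ are square-integrable on $X_\Gamma$. Write
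$$M_1=H^{1,0},\qquad H^{1,1}=\mathbb C\kappa\oplus M_2,$$
where $\kappa$ is the invariant Kähler form and $M_2$ consists of the primitive forms.

**Automorphic representations.** Regard $M_k$ as a space of forms on $\mathbb B$. For a $G(\mathbb Q)$-stable subspace $N\subset M_k$, let $\widetilde N$ be the space of $G(\mathbb Q)$-equivariant maps $G(\mathbb A_f)\to N$ that are right invariant under an open subgroup. Extension by zero shows that evaluation at $1$ maps $\widetilde N$ onto $N$.

The $G(\mathbb A_f)$-module $\widetilde M_k$ is semisimple. The coefficients of the forms in an irreducible submodule generate an irreducible representation $\pi\subset L^2_{\rm disc}([G])$, whose component $\pi_\infty$ is generated by the $K$-type $\tau_k$; see [BG] and [BW, VI.4]. We say that such a $\pi$ is *of type $k$*. No component $\pi_p$ has a non-zero $G'(\mathbb Q_p)$-invariant vector. Otherwise, by strong approximation, the forms in $\pi$ would be $G'(\mathbb A)$-invariant.

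**Constant terms.** Write $V=\mathbb F\ell\oplus V_0\oplus\mathbb F\ell'$, with $\ell,\ell'$ isotropic and $V_0$ their definite orthogonal complement. Let $P$ be the stabilizer of $\mathbb F\ell$. Its Levi factor is $\mathbb F^\times\times\mathrm U(V_0)$, and the square root of its modulus character is $|a|^{m/2}$, where $|\cdot|$ is the idele norm of $\mathbb F$.

**Lemma 2.1.** *Let $\pi$ be of type $k$, and put $s_0=(m-k)/2$. The constant terms of $\pi$ along $P$ lie in a finite direct sum of normalized induced representations*
$$I(\chi,\sigma)=\operatorname{Ind}_P^G\bigl(\chi|\cdot|^{-s_0}\otimes\sigma\bigr).$$
*Here $\chi$ is a unitary Hecke character and $\sigma$ is an irreducible automorphic representation of $\mathrm U(V_0)$. The group $\mathrm{SU}(m-1)$ acts on $\sigma_\infty$ by the standard representation or its dual if $k=1$, and by the adjoint representation if $k=2$.*

*Proof.* Use Siegel domain coordinates $(\tau,z)\in\mathbb C\times\mathbb C^{m-1}$, with $y=\operatorname{Im}\tau-|z|^2>0$. The forms $dz_i$ and $\vartheta=\partial y$ are invariant under the unipotent radical of $P$. We have
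$$d\vartheta=-d\bar\vartheta=\Omega:=\sum dz_i\wedge d\bar z_i,$$
and $\kappa$ is proportional to $\Omega/y+\vartheta\wedge\bar\vartheta/y^2$. The measure at the cusp is $y^{-m-1}dy$.

The constant term $\alpha$ of a form in $M_k$ is closed, and its coefficients in this frame depend only on $y$. For $k=1$, this forces $\alpha=\sum a_i\,dz_i$ with constant $a_i$. For $k=2$, write
$$\alpha=A+b\wedge\bar\vartheta+\vartheta\wedge c+e\,\vartheta\wedge\bar\vartheta,$$
where $A,b,c$ involve only the $dz_i$ and $d\bar z_i$. Closedness gives $b\wedge\Omega=c\wedge\Omega=0$, so $b=c=0$. It then gives $dA/dy=-e\Omega$. Primitivity gives $\operatorname{tr}A=-ye$. Hence $\operatorname{tr}A=Cy^{m-1}$, and $C=0$ by square-integrability. So $\alpha=A$ is constant and has trace zero.

In both cases the pointwise norm of $\alpha$ is a constant times $y^{k/2}$. This gives the exponent $k/2-m/2$ and the stated action of $\mathrm{SU}(m-1)$. ∎

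## 3 Weil representation and theta forms

**The Weil representation.** Let $\psi$ be the standard character of $\mathbb Q\backslash\mathbb A$ or its inverse; the choice is made below. For a hermitian space $W$ over $\mathbb F$, a choice of splitting characters [Ku] gives the Weil representation $\Omega_W=\Omega_{W,\infty}\otimes\Omega_{W,f}$ of $G(\mathbb A)\times\mathrm U(W)(\mathbb A)$. The theta functional is invariant under rational points and defines theta functions $\theta(g,\Phi)$ on $[G]$.

The groups $G'(\mathbb Q_v)$ are perfect, so the restriction to $G'(\mathbb A)$ is independent of the splitting. For this restriction,
$$\Omega_{W\oplus W'}=\Omega_W\otimes\Omega_{W'},\qquad\overline{\Omega}_W=\Omega_{-W},$$
compatibly with theta functions. For the line $\langle t\rangle$, $t\in\mathbb Q^\times$, we write $\Omega_t$.

In the mixed model attached to $P$, a vector $\Phi$ is a Schwartz function on $W(\mathbb A)$ with values in the Weil representation for $(V_0,W)$. An idele $a$ acts by dilation followed by multiplication with $\chi(a)|a|^{\dim W/2}$. We call $\chi$ *the character of the splitting*. This model shows that, on a Siegel set,
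$$|\theta(g,h\Phi)|\le C_\Phi\,\|h\|^{A}\,y(g)^{\dim W/2},\qquad h\in \mathrm U(W)(\mathbb A),\tag{2}$$
for some $A$ and a continuous seminorm $C_\Phi$. In particular, theta functions are square-integrable for $\dim W\le2$.

**Finite places.** A *hyperbolic pair* in $V_p$ is a pair of isotropic vectors $e,e'$ with $\langle e,e'\rangle=\delta^{-1}$. As $m\ge4$, every $V_p$ contains two orthogonal hyperbolic pairs. Any $r$ orthogonal pairs determine a subgroup $\mathrm{Sp}_{2r}(\mathbb Q_p)\subset G'(\mathbb Q_p)$. The restriction of $\Omega_{W,p}$ to this subgroup is a multiple of the usual Weil representation on $\mathcal S(W_p^r)$, with $W_p$ viewed as a quadratic space.

**Lemma 3.1.**

1. *Suppose that $W_p$ is an anisotropic plane, or that $W_p$ is a line and $p$ ramifies in $\mathbb F$. Then $\Omega_{W,p}$ has no non-zero vector fixed by the group $\mathrm{SL}_2(\mathbb Z_p)$ of a hyperbolic pair.*
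2. *If $W_p$ is non-split of dimension $2$ or $4$, then $\Omega_{W,p}$ has no non-zero $G'(\mathbb Q_p)$-invariant linear form.*

*Proof.* 1) The vectors of integral norm in the anisotropic space $W_p$ form an even lattice $\Lambda$. It is properly contained in its dual $\Lambda'$, because an even unimodular $\mathbb Z_p$-lattice is isotropic in rank $4$ and has unramified discriminant in rank $2$. A fixed function is supported on $\Lambda$, and so is its Fourier transform. The function is therefore invariant under translation by $\Lambda'$, and must vanish.

2) As a quadratic space, $W_p$ has dimension $4$ or $8$ and lies in the Witt tower of the quaternion norm form. The trivial representation of $\mathrm{Sp}_4(\mathbb Q_p)$ occurs in the split tower in dimension $0$. By the conservation relation [SZ], it first occurs in the quaternionic tower in dimension $12$. ∎

For a unitary $G'(\mathbb A_f)$-module $H$, let $H[W]$ be the sum of the images of all equivariant maps $\Omega_{W,f}\to H$. Suppose that $W$ and $W'$ have the same dimension, $1$ or $2$. Applying part 2 to $W\oplus(-W')$ gives
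$$H[W]\perp H[W']\quad\text{if } W_p\not\simeq W'_p\text{ for some prime }p.\tag{3}$$

**Theta forms.** The Fock model of $\Omega_{t,\infty}$ is a polynomial ring $\mathbb C[x_1,\dots,x_m,x_0]$. We fix the sign of $\psi$ so that, for $t>0$, it decomposes under $K$ as
$$\bigoplus_{a,b\ge0}\operatorname{Sym}^a(\mathrm{st})\otimes{\det}^{1+b}.\tag{4}$$
Here $a$ is the degree in $x_1,\dots,x_m$ and $b$ is the degree in $x_0$.

Thus $\mathfrak p^+$ occurs once, as the span of $x_1,\dots,x_m$. Denote this embedding by $\varphi_t$. No constituent of $\bigwedge^2(\mathfrak p^+\oplus\mathfrak p^-)$ occurs in (4), so $\varphi_t$ is a cocycle. Hence
$$\omega_t(\Phi)=\theta(\,\cdot\,,\varphi_t\otimes\Phi),\qquad\Phi\in\Omega_{t,f},$$
is a closed $(1,0)$-form on some $X_\Gamma$. It differs from its harmonic representative by the differential of a pluriharmonic function. That function is constant, since any two points of $X_\Gamma$ lie on a connected complete curve. So $\omega_t(\Phi)\in M_1$.

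Let $H_t$ be the space of these forms, and put $H_{-t}=\overline{H_t}$. These spaces are stable under $G(\mathbb Q)$. They depend only on $t$ modulo $N(\mathbb F^\times)$, and $H_t\subset H^1[\langle t\rangle]$.

**Lemma 3.2.** *For all $t,t'>0$, the cup product $H_t\wedge H_{-t'}\subset H^{1,1}$ is non-zero.*

*Proof.* In a Schrödinger model, the theta functional is $\sum_\xi\Phi_\infty(\xi)\Phi_f(\xi)$. It is non-zero if $\Phi_\infty(\xi_0)\ne0$ for a rational $\xi_0$ and $\Phi_f$ is the characteristic function of a small neighbourhood of $\xi_0$. Hence $H_t\ne0$.

Take $0\ne\omega'\in H_{t'}$. Choose an $\mathbb F$-rational point of $\mathbb B$ at which neither $\omega'$ nor the whole of $H_t$ vanishes. Its stabilizer in $G(\mathbb Q)$ acts irreducibly on the cotangent space, so the values of $H_t$ span that space. Thus $\omega\wedge\omega'\ne0$ for some $\omega\in H_t$.

At a suitable neat level, let $Y$ be a general complete intersection surface in the Baily–Borel compactification. It misses the cusps, and $\omega\wedge\omega'$ does not vanish on it. Then $\int_Y(\omega\wedge\bar\omega')\wedge(\omega'\wedge\bar\omega)\ne0$, so the class of $\omega\wedge\bar\omega'$ is non-zero. ∎

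Let $N_1\subset M_1$ be the orthogonal complement of all $H_t$ with $t>0$. Let $N_2\subset M_2$ consist of the forms orthogonal to all $H_t\wedge H_{-t'}$ with $t,t'>0$. Both spaces are $G(\mathbb Q)$-stable. The next lemma is an instance of Howe's method of joint harmonics [How].

**Lemma 3.3.** *Let $\pi$ be generated by an irreducible submodule of $\widetilde N_k$. Then $\pi$ is orthogonal to all theta functions attached to spaces $W$ with $\dim W\le k$, for every splitting.*

*Proof.* Suppose not. Integrate along the fibres of the determinant and translate by an element of $G(\mathbb A_f)$. We find that the $G'(\mathbb A)$-invariant pairing
$$B(\phi,\Phi)=\int_{[G']}\phi(g)\,\overline{\theta(g,\Phi)}\,dg$$
on $\pi\times\Omega_W$ is non-zero. Fock vectors are dense, and $\tau_k$ generates $\pi_\infty$. So $B(\phi,\Phi_\infty\otimes\Phi_f)\ne0$ for a coefficient $\phi$ of some $\alpha\in N_k$ and a Fock vector $\Phi_\infty$ of $K$-type $\tau_k$.

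If $k=1$, then (4) shows that $W=\langle t\rangle$ with $t>0$ and that $\Phi_\infty\in\varphi_t(\mathfrak p^+)$. By Schur's lemma, $\alpha$ is not orthogonal to $\omega_t(\Phi_f)$. This is a contradiction.

Let $k=2$. The centre of $K$ acts trivially on $\tau_2$, but with positive weights on (4). Therefore $W=\langle t\rangle\oplus\langle-t'\rangle$ with $t,t'>0$. Denote the Fock variables of the second line by $y_1,\dots,y_m,y_0$. Let $\mathcal H$ be the space of polynomials $\sum_{i,j\ge1}a_{ij}x_iy_j$ with $\sum a_{ii}=0$. By (4), the $\tau_2$-isotypic subspace is
$$\mathbb C[r,r_0]\,\mathcal H,\qquad r=\sum_{i\ge1}x_iy_i,\quad r_0=x_0y_0.$$
The complexified Lie algebra of $\mathrm U(W)(\mathbb R)$ contains operators
$$r+c\,\partial_{x_0}\partial_{y_0}\qquad\text{and}\qquad r_0+c'\sum_{i\ge1}\partial_{x_i}\partial_{y_i},$$
with constants $c,c'$. By induction on the degree, they generate the isotypic subspace from $\mathcal H$.

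Hence $B(\phi,h\Psi\otimes\Phi_f)\ne0$ for some $\Psi\in\mathcal H$ and $h\in\mathrm U(W)(\mathbb R)$. By density we may take $h\in\mathrm U(W)(\mathbb Q)$. Invariance of the theta functional then gives $B(\phi,\Psi\otimes h^{-1}\Phi_f)\ne0$. Write $h^{-1}\Phi_f$ as a sum of pure tensors. Since $\mathcal H$ is the image of $\tau_2$ under $\varphi_t\otimes\bar\varphi_{t'}$, the primitive harmonic form $\alpha$ is not orthogonal to some $\omega_t(\Phi_1)\wedge\overline{\omega_{t'}(\Phi_2)}$. This is again a contradiction. ∎

## 4 A pole of the standard $L$-function

Let $\pi$ be of type $k$. For a prime $\mathfrak q$ of $\mathbb F$ outside a large finite set $S$, let $a_{\mathfrak q,0},\dots,a_{\mathfrak q,m}$ be the Satake parameters of the unramified local base change of $\pi$. For a Hecke character $\chi$, put
$$L^S(s,\pi\times\chi)=\prod_{\mathfrak q\notin S}\prod_{i=0}^m\bigl(1-\chi(\mathfrak q)\,a_{\mathfrak q,i}\,N\mathfrak q^{-s}\bigr)^{-1}.$$
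For cuspidal $\pi$, the doubling method continues this function meromorphically. We call $\chi$ *conjugate self-dual* if $\chi(\bar a)=\chi(a)^{-1}$.

**Proposition 4.1.** *Let $\pi$ be cuspidal of type $k$, and put $s_k=(m+2-k)/2$. There is a unitary conjugate self-dual Hecke character $\chi$ such that $L^S(s,\pi\times\chi)$ is holomorphic for $\operatorname{Re}s>s_k$ and has a pole at $s_k$.*

*Proof.* *1) The congruence relation.* The quotients $G(\mathbb Q)\backslash\mathbb B\times G(\mathbb A_f)/K_f$ are unions of components of the Shimura variety $\mathrm{Sh}$ of $\mathrm{GU}(V)$. So $\pi_f$ is a quotient of the restriction of an irreducible $\mathrm{GU}(V)(\mathbb A_f)$-module $\Pi\subset H^k(\mathrm{Sh},\mathbb C)$. Fix an isomorphism $\overline{\mathbb Q}_l\simeq\mathbb C$. The absolute Galois group of $\mathbb F$ then acts on
$$R=\operatorname{Hom}\bigl(\Pi,H^k(\mathrm{Sh})\bigr)\ne0.$$

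The Eichler–Shimura congruence relation holds on this cohomology; see [Wed] and, for non-compact varieties, [DHKZ] and [ZWu]. It says that, for almost all split primes $\mathfrak q\mid p$, the geometric Frobenius $\mathrm{Fr}_{\mathfrak q}$ on $R$ is annihilated by
$$\prod_{i=0}^m\bigl(T-p^{m/2}\,\xi(\mathfrak q)\,a_{\mathfrak q,i}^{\epsilon}\bigr).\tag{5}$$
The sign $\epsilon=\pm1$ depends only on conventions. The Hecke character $\xi$ has finite order and is determined by the central character of $\Pi$.

By purity, all eigenvalues of $\mathrm{Fr}_{\mathfrak q}$ on $R$ have absolute value $p^{k/2}$. Hence some $a_{\mathfrak q,i}^\epsilon$ has absolute value $p^{-(m-k)/2}$.

*2) Split primes.* By Tadić [Ta], the Satake parameters of a unitary spherical representation of $\mathrm{GL}_{m+1}(\mathbb Q_p)$ form a union of strings
$$\bigl\{up^{(b-1)/2},\,up^{(b-3)/2},\dots,up^{-(b-1)/2}\bigr\},\qquad|u|=1,$$
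and of pairs of such strings multiplied by $p^{\pm\beta}$, where $0<\beta<\tfrac12$.

The parameter found in step 1 has exponent in $\frac12\mathbb Z$. It therefore lies in an unshifted string, of length $b\ge m+1-k$ with $b\equiv m+1-k\pmod 2$. The length $m+1$ is excluded because $\pi_p$ is not one-dimensional. So $b=m+1-k$. Denote the centre of this string by $u_{\mathfrak q}$. The other $k$ parameters have absolute values between $p^{-(k-1)/2}$ and $p^{(k-1)/2}$.

Since $m-k>k-1$, the polynomial (5) has exactly one root of absolute value $p^{k/2}$, and this root is simple. Thus $\mathrm{Fr}_{\mathfrak q}$ acts on $R$ as the scalar $p^{k/2}\xi(\mathfrak q)u_{\mathfrak q}^\epsilon$.

Split primes have density one among the primes of $\mathbb F$. By Chebotarev's theorem, the Galois group acts on $R$ through a character. This character is Hodge–Tate, so it comes from an algebraic Hecke character [Se, Ch. III]. Consequently $u_{\mathfrak q}=\chi(\mathfrak q)^{-1}$ for a unitary Hecke character $\chi$. The parameters at $\bar{\mathfrak q}$ are the inverses of those at $\mathfrak q$, so $\chi$ is conjugate self-dual.

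We have $s_k>(k+1)/2$. Therefore the product $L_{\rm split}$ over the split primes converges absolutely for $\operatorname{Re}s>s_k$. Only the top element of each long string contributes to its divergence at $s_k$, and
$$\log L_{\rm split}(s)=\log\frac1{s-s_k}+O(1)\qquad(s\downarrow s_k).\tag{6}$$

*3) Inert primes.* Let $p\notin S$ be inert, and order its parameters so that $|a_0|\ge|a_1|\ge\cdots$. The group $G(\mathbb Q_p)$ has rank at least $2$, and $\pi_p$ is unitary without $G'(\mathbb Q_p)$-invariant vectors. Apply [Oh, Theorem 1.1] to the strongly orthogonal roots $2e_1,2e_2$. It bounds the smooth matrix coefficients of $\pi_p$ at
$$\operatorname{diag}(p^{n_1},p^{n_2},1,\dots,1,p^{-n_2},p^{-n_1}),\qquad n_1\ge n_2\ge0,$$
by $O_\varepsilon\bigl(p^{-(1-\varepsilon)(n_1+n_2)}\bigr)$.

The square root of the modulus character at this element is $p^{-mn_1-(m-2)n_2}$. By Casselman's asymptotics, the bound applies to every exponent of the Jacquet module, and in particular to the Langlands exponent. The rays $(n,0)$ and $(n,n)$ give
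$$|a_0|\le p^{m-1},\qquad|a_0a_1|\le p^{2m-4}.$$
Hence $|a_i|\le p^{m-2}$ for $i\ge1$.

The product $L_{\rm inert}$ therefore converges absolutely for $\operatorname{Re}s>m/2$. Since $s_k\ge m/2$, we get, as $s\downarrow s_k$,
$$|\log L_{\rm inert}(s)|\le\sum_{p\text{ inert}}p^{m-1-2s}+O(1)\le\frac12\log\frac1{s-s_k}+O(1).$$
Together with (6), this gives $|L^S(s,\pi\times\chi)|\gg(s-s_k)^{-1/2}$. As the function is meromorphic, it has a pole at $s_k$. ∎

## 5 Generation by theta forms

We use a theorem of Jiang and Wu [JW, §§2–3], combined with Wu's theorem that lifting back from the first occurrence recovers the original representation [CWu].

**Theorem 5.1 (Jiang–Wu, Wu).** *Let $Y$ be a hermitian space of dimension $n$, and let $Y_1$ be its sum with a split plane. Let $\sigma$ be an irreducible cuspidal representation of $\mathrm U(Y)(\mathbb A)$, and let $\chi$ be a conjugate self-dual Hecke character. Suppose that the Eisenstein series on $\mathrm U(Y_1)$ induced from $\chi|\cdot|^s\otimes\sigma$ has a pole at $s_*>0$. This holds if $L^S(s,\sigma\times\chi)$ has a pole at $s_*>\frac12$ and is holomorphic for $\operatorname{Re}s>s_*$.*

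*Then $\sigma$ is the space of theta lifts of an irreducible cuspidal representation of $\mathrm U(W)(\mathbb A)$, for some $W$ with $\dim W\le n+1-2s_*$ and the splitting with character $\chi$.*

**Proposition 5.2.** *We have*
$$H^{1,0}=\sum_{t>0}H_t,\qquad H^{1,1}=\sum_{t,t'>0}H_t\wedge H_{-t'}.$$

*Proof.* We first show that $N_k=0$. Otherwise, let $\pi$ be generated by an irreducible submodule of $\widetilde N_k$. By Lemma 3.3, the bound (2) and Fubini's theorem,

> $(\ast)$ $\pi$ is orthogonal to all theta lifts of cusp forms on groups $\mathrm U(W)$ with $\dim W\le k$.

*1) The cuspidal part.* Suppose that the projection of $\pi$ to the cuspidal spectrum is non-zero. It is then an irreducible cuspidal representation of type $k$. By Proposition 4.1 and Theorem 5.1, it consists of theta lifts from a space of dimension at most $m+2-2s_k=k$. This contradicts $(\ast)$. Hence $\pi$ is orthogonal to all cusp forms.

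*2) The constant terms.* Let $I=I(\chi,\sigma)$ be a summand in Lemma 2.1 to which $\pi$ projects non-trivially. We claim that $I$ has only one irreducible subrepresentation. It suffices to prove this locally. At the real place it follows from the Langlands classification, since $P$ is minimal and $s_0>0$.

Let $p$ be finite. The group $\mathrm{SU}(V_0)(\mathbb Q_p)$ is non-compact because $\dim V_0\ge3$, and $\sigma_\infty$ is non-trivial on $\mathrm{SU}(m-1)$. By strong approximation, $\sigma_p$ is infinite-dimensional. By the Howe–Moore theorem, its matrix coefficients vanish at infinity modulo the centre.

Consider the normalized Jacquet module of $\sigma_p$ along the stabilizer of a line, taken isotropic if $p$ is non-split. By what we have just seen, its exponents on $\mathrm{GL}_1$ are strictly greater than $-(m-2)/2$, and hence than $-s_0$. At split $p$, the dual statement holds for the stabilizer of a hyperplane. The geometric lemma now shows that $\chi_p|\cdot|^{-s_0}\otimes\sigma_p$ occurs exactly once in the Jacquet module of $I_p$ along $P$. By Frobenius reciprocity, it occurs in the Jacquet module of every irreducible subrepresentation. This proves the claim.

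*3) The residual part.* By Langlands' description of the residual spectrum in rank one [MW], the character $\chi$ is conjugate self-dual, and the Eisenstein series attached to $\chi\otimes\sigma$ has a pole at $s_0$. Apply Theorem 5.1 to $Y=V_0$. It shows that $\sigma$ is the theta lift of a cuspidal representation $\rho$ of some $\mathrm U(W)$, with $\dim W\le m-2s_0=k$. For $\dim W=1$, the Fock model contains only symmetric powers of the standard representation of $\mathrm{SU}(m-1)$ or of its dual. So the description of $\sigma_\infty$ in Lemma 2.1 forces $\dim W=k$.

Let $\Theta$ be the theta lift of $\rho$ to $G$, for the splitting with character $\chi$. By Rallis' tower property ([Ra], and [CWu] for unitary groups), the constant term of the lift formed with $\Phi$ is $\chi(a)|a|^{k/2}$ times the lift to $\mathrm U(V_0)$ formed with $\Phi(0)$. Thus the constant terms of $\Theta$ form a non-zero subrepresentation of $I$. By step 2 and the semisimplicity of $\Theta\subset L^2_{\rm disc}([G])$, it contains the image of $\pi$ in $I$.

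Doing this for every summand, we can write each $\phi\in\pi$ as a sum of a cusp form and of theta lifts as in $(\ast)$. By step 1 and $(\ast)$, the form $\phi$ is orthogonal to itself. This contradiction shows that $N_k=0$.

By admissibility, the first assertion follows. Likewise, the submodule $\sum H_t\wedge H_{-t'}$ of $\mathbb C\kappa\oplus M_2$ projects onto $M_2$. It also projects onto $\mathbb C\kappa$, since $i\omega\wedge\bar\omega$ has positive inner product with $\kappa$ for $\omega\ne0$. As $M_2$ has no trivial constituent, the second assertion follows. ∎

## 6 Maps to the elliptic curve $E$

Distinct classes in $\mathbb Q^\times/N(\mathbb F^\times)$ differ at some finite prime, by the Hasse norm theorem and Hilbert reciprocity. Hence (3) and Proposition 5.2 give
$$H^1=\bigoplus_{t\in\mathbb Q^\times/N(\mathbb F^\times)}H_t,\qquad H_t=H^1[\langle t\rangle].$$

Let $\gamma\in\operatorname{Aut}(\mathbb C)$ act on roots of unity through $u=(u_p)\in\widehat{\mathbb Z}^\times$. It acts semilinearly on $H^k$ through the rational structure, and it commutes with $G'(\mathbb A_f)$. It changes $\psi_p(x)$ into $\psi_p(u_px)$. By the Stone–von Neumann theorem and the uniqueness of the splitting over $G'(\mathbb Q_p)$,
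$${}^\gamma\Omega_{W_p}\simeq\Omega_{u_pW_p},\tag{7}$$
where $u_pW_p$ denotes $W_p$ with its form multiplied by $u_p$.

**Proposition 6.1.** *For neat $\Gamma$, the Albanese variety of $\overline X_\Gamma$ is isogenous to a power of $E$.*

*Proof.* By class field theory, there is an $r\in\mathbb Q^\times$ of sign $\gamma(\delta)/\delta$ such that $r/u_p$ is a local norm for every $p$. By (7), we have $\gamma H_t=H_{rt}$. So $\gamma$ preserves $H^{1,0}$ and $H^{0,1}$ if it fixes $\delta$, and exchanges them otherwise.

The endomorphism of $H^1(\overline X_\Gamma,\mathbb C)$ equal to $\delta$ on $H^{1,0}$ and to $-\delta$ on $H^{0,1}$ therefore commutes with $\operatorname{Aut}(\mathbb C)$. Hence it is rational. So the Albanese variety is isogenous to $\mathbb C^q/\Lambda$, with $\Lambda$ stable under scalar multiplication by $\mathcal O$. Such a torus is isogenous to $E^q$. ∎

*Proof of Theorem 1.4.* By Proposition 6.1, the space $H^{1,0}$ is spanned by forms $f^*dz$, for morphisms $f:\overline X_{\Gamma'}\to E$ at neat levels $\Gamma'$. By Proposition 5.2, each $f^*dz$ is a sum of theta forms.

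By polarization, $f^*dz\wedge\overline{g^*dz}$ is a complex linear combination of the forms $j^*(dz\wedge d\bar z)$ for $j=f$, $g$, $f+g$ and $f+\delta g$. Each of these is zero or represents a multiple of the class of a fibre of $j$. By Proposition 5.2, classes of fibres span $H^{1,1}$.

These classes are rational. Since $H^2(X_\Gamma,\mathbb Q)$ is finite-dimensional, there is a neat normal congruence subgroup $\Gamma'\subset\Gamma$ such that the push-forwards of fibres on $X_{\Gamma'}$ span $\operatorname{NS}(X_\Gamma)_{\mathbb Q}$. By Proposition 6.1, differences of fibres span $\operatorname{Pic}^0(\overline X_{\Gamma'})_{\mathbb Q}$. The theorem follows from (1). ∎

## 7 Heegner divisors

For $d\in\mathcal Q$, put $W_d=\langle1\rangle\oplus\langle-d\rangle$. This plane is anisotropic exactly at the primes where $(D_{\mathbb F},d)$ ramifies. For $t>0$, it is isometric to $\langle t\rangle\oplus\langle-td\rangle$. By (3) and Proposition 5.2,
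$$H^{1,1}=\bigoplus_{d\in\mathcal Q}H^{1,1}[W_d],\qquad H^{1,1}[W_d]=\sum_{t>0}H_t\wedge H_{-td},\tag{8}$$
and the first sum is orthogonal.

**Lemma 7.1.** *Let $K_f\subset G'(\mathbb A_f)$ be compact and open, put $\Gamma=G'(\mathbb Q)\cap K_f$, and let $\lambda\in V$ have negative norm. Then $V\cap K_f\lambda=\Gamma\lambda$.*

*Proof.* Let $\lambda'=g\lambda\in V$ with $g\in K_f$. By Witt's theorem, $\lambda'=\gamma\lambda$ with $\gamma\in G'(\mathbb Q)$. The stabilizer $\mathrm{SU}(\lambda^\perp)$ has signature $(1,m-1)$, so it satisfies strong approximation. Hence $\gamma^{-1}g=\gamma_1g_1$, where $\gamma_1\in G'(\mathbb Q)$ and $g_1\in K_f$ both fix $\lambda$. Then $\gamma\gamma_1\in\Gamma$ takes $\lambda$ to $\lambda'$. ∎

**Proposition 7.2.** *The classes of prime Heegner divisors of all levels span $H^{1,1}[W_1]$.*

*Proof.* Let $\mathcal Z$ be their span. Since $W_1$ is split, $\Omega_{W_1,f}$ is the space $\mathcal S(V(\mathbb A_f))$, with $G'(\mathbb A_f)$ acting linearly. For $n<0$, put
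$$Z(n,\Phi)=\sum_{\lambda\in V,\ \langle\lambda,\lambda\rangle=n}\Phi(\lambda)\,\lambda^\perp.$$
The map $\Phi\mapsto[Z(n,\Phi)]$ is equivariant, so its image lies in $H^{1,1}[W_1]$. An orbit $K_f\lambda$ is compact and open among the adelic vectors of the same norm. By Lemma 7.1, every prime Heegner divisor is therefore a multiple of some $Z(n,\Phi)$. Thus $\mathcal Z\subset H^{1,1}[W_1]$.

For the converse, we use the theorem of Kudla and Millson [KM]. Their theta form $\theta_{KM}(\tau,\Phi)$ is closed and has weight $m+1$ in $\tau$. Its cohomology class is
$$c\,\Phi(0)\,\kappa+\sum_{n>0}[Z(-n,\Phi)]\,e^{2\pi in\tau},$$
with a constant $c\ne0$. Modulo $\mathcal Z$, this is a constant modular form of positive weight, so it is zero. Hence $[\theta_{KM}(\tau,\Phi)]\in\mathcal Z$ for all $\tau$ and $\Phi$.

A decomposition $W_1\simeq\langle t\rangle\oplus\langle-t\rangle$ determines a point $\tau_0$ and a Fock model. In this model, the Kudla–Millson cocycle at $\tau_0$ is a non-zero multiple of $\varphi_t\wedge\bar\varphi_t$; see [BMM, Part 1]. So every product $\omega_t(\Phi_1)\wedge\overline{\omega_t(\Phi_2)}$ has the form $\theta_{KM}(\tau_0,\Phi)$. By (8), we conclude that $H^{1,1}[W_1]\subset\mathcal Z$. ∎

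*Proof of Theorem 1.3.* By the proof of Theorem 1.4, the space $H^{1,1}$ is spanned by divisor classes, and so it is defined over $\mathbb Q$. Scaling a local hermitian plane does not change its determinant modulo norms. By (7), each summand in (8) is therefore stable under $\operatorname{Aut}(\mathbb C)$, and so it is defined over $\mathbb Q$. It is also stable under $G(\mathbb Q)$.

Define $\operatorname{NS}_d(X_\Gamma)$ as the space of rational $\Gamma$-invariant classes in $H^{1,1}[W_d]$. Assertion 1 follows from Proposition 7.2 by pushing forward to level $\Gamma$. Assertion 2 follows from Lemma 3.2. ∎

## 8 The main theorem

We call a congruence subgroup $\Gamma$ *hyperbolic at $p$* if the closure of $\Gamma\cap G'(\mathbb Q)$ in $G'(\mathbb A_f)$ contains the subgroup $\mathrm{SL}_2(\mathbb Z_p)\subset G'(\mathbb Q_p)$ of some hyperbolic pair in $V_p$.

**Theorem 8.1.** *Let $m\ge4$, and let $\Gamma\subset\mathrm U(V)$ be a congruence subgroup.*

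1. *If $\Gamma$ is hyperbolic at $p$ and $(D_{\mathbb F},d)$ ramifies at $p$, then $\operatorname{NS}_d(X_\Gamma)=0$.*
2. *Suppose that $\Gamma$ is hyperbolic at all primes that do not split in $\mathbb F$, with at most one exception. Then prime Heegner divisors span $\operatorname{NS}(X_\Gamma)_{\mathbb Q}$.*
3. *If $\Gamma$ is hyperbolic at some prime that ramifies in $\mathbb F$, then $H^1(X_\Gamma,\mathbb C)=0$ and $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}=\operatorname{NS}(X_\Gamma)_{\mathbb Q}$.*

*Proof.* 1) The module $H^{1,1}[W_d]$ is a quotient of a direct sum of copies of $\Omega_{W_d,f}$. Taking invariants under a compact group is exact on smooth representations. So Lemma 3.1(1) shows that $H^{1,1}[W_d]$ has no non-zero $\mathrm{SL}_2(\mathbb Z_p)$-invariants.

2) For $d\ne1$, the indefinite algebra $(D_{\mathbb F},d)$ ramifies at two or more finite primes, and none of them splits in $\mathbb F$. By part 1, only $\operatorname{NS}_1(X_\Gamma)$ remains. Now apply Theorem 1.3.

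3) The argument of part 1 shows that no $H_t$ has non-zero $\Gamma$-invariants. Hence $H^1(X_\Gamma,\mathbb C)=0$. The last assertion follows by taking invariants in (1) for a neat normal subgroup. ∎

*Proof of Theorem 1.1.* Let $e,e'$ be the basis of the hyperbolic summand of $L$. For every $p$, the group $\mathrm{SL}_2(\mathbb Z_p)$ of this pair preserves $L_p$ and acts trivially on its discriminant group. By strong approximation, $\Gamma$ is hyperbolic at every prime. Apply parts 2 and 3 of Theorem 8.1. ∎

*Remark.* Suppose that $L$ is self-dual for the hermitian form rather than for the trace form. Then $\mathrm U(L)$ is hyperbolic at all unramified primes. Part 2 therefore applies whenever exactly one prime ramifies in $\mathbb F$, and it allows an arbitrary level structure at that prime.

*Proof of Corollary 1.2.* For a fractional ideal $\mathfrak a$, let $L_{\mathfrak a}$ be the lattice $\mathfrak aL$ with the form $\langle\cdot,\cdot\rangle/N\mathfrak a$. It is even and unimodular, and it has the same unitary group as $L$. Denote its Heegner divisors by $\mathbf H(n,\mathfrak a)$. Let $\mathbf P(n,\mathfrak a)$ be the subsum over primitive vectors, that is, those lying in no $\mathfrak qL_{\mathfrak a}$. Both divisors depend only on $n$ and the class of $\mathfrak a$, and
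$$\mathbf H(n,\mathfrak a)=\sum_{\mathfrak b\subset\mathcal O,\ N\mathfrak b\mid n}\mathbf P(n/N\mathfrak b,\mathfrak a\mathfrak b).\tag{9}$$

The trace form is even and unimodular of signature $(2,2m)$. So $m\equiv1\pmod4$, and in particular $m\ge5$. Locally, a primitive isotropic vector of an even unimodular lattice lies in a hyperbolic plane, and this plane splits off. Such a vector exists as long as the rank is at least $2$. Thus every completion of $L_{\mathfrak a}$ is a sum of at least three hyperbolic planes. In particular, Theorem 8.1 shows that prime Heegner divisors span $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}$.

Over the semilocal ring $\mathcal O\otimes\mathbb Z_p$ and in Witt index at least $3$, the group generated by Eichler transformations is transitive on primitive vectors of given norm [MKV, Theorem 8.1]. These transformations have determinant $1$. By Lemma 7.1, each $\mathbf P(n,\mathfrak a)$ is therefore a multiple of a single prime Heegner divisor. Every prime Heegner divisor arises in this way. By (9) and induction on $|n|$, the $\mathbf H(n,\mathfrak a)$ span $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}$.

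For each of the $h$ ideal classes, the generating series of the $\mathbf H(n,\mathfrak a)$ is a modular form of weight $m+1$ for $\mathrm{SL}_2(\mathbb Z)$, whose constant term is a multiple of $\kappa$ [Hof, Theorem 10.1]. Modulo the line of $\kappa$, it is a cusp form. This gives the upper bound.

If $h=1$, then $L$ splits a hyperbolic plane globally. By [Ya, Corollary 1.5], the $\mathbf H(n)$ then span a space of dimension exactly $1+\dim S_{m+1}(\mathrm{SL}_2(\mathbb Z))$. ∎
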